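\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\girth}{girth}
\newcommand{\Ts}{\textup{(T$^*$)}}

\begin{document}
\title{An Exact Limit of Hyperbolic Groups with Property (T$^*$)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite graphical small cancellation group $G$ that has both Property A and Property \Ts. Thus $G$ is an exact limit of hyperbolic groups on which the invariant mean on Herz--Schur multipliers is weak$^*$ continuous. Every uniformly Lipschitz affine action of $G$ on an $L^p$-space with $1<p<\infty$ has a fixed point. The rigidity comes from sampling the edges of a graph of large girth twice.
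\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

A hyperbolic group can have Kazhdan's Property (T), but it always keeps some of the flexibility of groups with the Haagerup property. It is weakly amenable \cite{Oz08}, and it acts properly and isometrically on $\ell^p$ for large $p$ \cite{Yu}. Gartland and Zheng \cite{GZ} recently showed that it acts properly by uniformly Lipschitz affine maps on $\ell^p$ for $p<\frac{Q}{Q-1}$, where $Q$ is the conformal dimension of its boundary. Shalom's conjecture asks for such an action when $p=2$.

At the opposite extreme is Property \Ts{} of Haagerup, Knudby and de Laat \cite{HKdL}, recalled in \S\ref{ss:mult}. For an infinite group it excludes weak amenability, the weak Haagerup property and the approximation property (AP) of Haagerup and Kraus. It also implies Property (T) for uniformly bounded representations on Hilbert spaces \cite{Ver}. It is natural to ask whether rigidity of this strength needs higher rank or wild coarse geometry.

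\begin{question}\label{q}
Can an infinite exact group that is a direct limit of hyperbolic groups have Property \Ts?
\end{question}

\noindent The following results bear on Question~\ref{q}.
\begin{enumerate}
\item The AP implies exactness \cite{HK}. Lafforgue and de la Salle \cite{LdlS} disproved the converse with $\mathrm{SL}(3,\mathbb Z)$, and Property \Ts{} was introduced and proved for simple Lie groups of higher rank in \cite{HKdL}.
\item L\'ecureux, de la Salle and Witzel \cite{LSW} showed that cocompact lattices on $\tilde A_2$-buildings fail the AP. These groups need not be linear, but their geometry still has rank two.
\item The groups of Gromov \cite{Gro} and Osajda \cite{Osa} that contain expanders are limits of hyperbolic groups. They fail the AP because they are not exact. Fixed point theorems for random groups of this kind are found in \cite{NS,Nay}.
\item Finitely generated classical $C'(1/6)$ groups have the Haagerup property \cite{AO} and finite Assouad--Nagata dimension \cite{Sle}.
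\end{enumerate}

We answer Question~\ref{q} positively. The small cancellation terminology is explained in \S\ref{ss:sc}.

\begin{theorem}\label{thm:main}
There is an infinite torsion-free group $G$ on two generators, with a graphical $C'(1/40)$ presentation by finite graphs, such that
\begin{enumerate}
\item $G$ has Property A, and hence is exact;
\item $G$ has Property \Ts;
\item for every $1<p<\infty$, every uniformly Lipschitz affine action of $G$ on an $L^p$-space has a fixed point.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $G$ be the group of Theorem~\ref{thm:main}.
\begin{enumerate}
\item $G$ has neither the AP nor the weak Haagerup property. The algebra $C^*_r(G)$ is exact and fails the operator space approximation property.
\item Every finitely presented subgroup of $G$ is weakly amenable, and $G$ contains no $\mathbb Z^2$.
\item Every homomorphism to $G$ from a finitely presented group with Property \Ts{} is trivial. In particular, Property \Ts{} is not open in the space of marked groups.
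\item For $1\le p<\infty$, the group $G$ has a proper uniformly Lipschitz affine action on $\ell^p$ if and only if $p=1$.
\end{enumerate}
\end{corollary}

\noindent Both statements are proved at the end of \S\ref{sec:mean}, where the theorem appears again as Theorem~\ref{thm:main2}. They do not settle Shalom's conjecture, since $G$ is not finitely presented. They show instead that, apart from the case $p=1$, none of the flexibility listed above survives passage to a limit, even an exact one.

\subsection{Proof strategy and its inspiration}

\subsubsection{Strategy}
Let $a,b$ be the generators. We look for finitely supported probability measures $\nu_k$ on $G$ such that, for $s\in\{1,a,b\}$, the measures $\nu_k$ and $s\nu_{k+1}$ give nearly the same integral to every multiplier in the unit ball. If the errors are summable, the case $s=1$ shows that $(\nu_k)$ converges in the predual of the multipliers. The other two cases show that the limit is invariant.

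The measure $\nu_k$ is uniform on a set $W_k$ of words. For each $k$ and $s$ we take a finite graph of large girth and high degree and choose two random families of edges in it. One family is labeled by $W_k$ and the other by $sW_{k+1}$. The two adjacency operators are close in norm, because both are close to their common expectation. Once the labeled graph is imposed as a relator, this closeness is exactly the comparison we want.

Each word occurs at most once in each graph, so the relators overlap little. We design the words so that the relators have uniformly subexponential growth. This keeps expanders out of $G$ and yields Property A.

\subsubsection{Inspiration}
Forcing rigidity by randomly labeled graphs is Gromov's idea \cite{Gro}. Obtaining an element of the predual from a Cauchy sequence of comparisons is the scheme of \cite{LdlS,HKdL}. Our proof of Property A adapts the averaging argument for hyperbolic groups in \cite[\S5.3]{BO}, with Strebel's curvature count \cite{Str} in place of thin triangles.

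\subsection{Organization}
Definitions and quoted results are collected in \S\ref{sec:prelim}. The random samples are chosen in \S\ref{sec:sample} and turned into a presentation in \S\ref{sec:group}. The criterion for Property A is stated there as Theorem~\ref{thm:A} and proved in the Appendix. In \S\ref{sec:mean} we construct the invariant mean and the fixed points.

\subsection{Comparison with the work of Lafforgue and de la Salle}
In \cite{LdlS}, multipliers are compared at neighboring points of a Weyl chamber, using incidence operators between points and lines over finite rings. Rank two is what allows these comparisons to be chained. Here the comparisons are imposed one at a time, and they chain because consecutive graphs share a set of labels. Any finite part of the chain defines a hyperbolic group, so Property \Ts{} appears only in the limit. The price is that we obtain neither a finite presentation nor Lafforgue's strong Property (T).

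\section{Preliminaries}\label{sec:prelim}

Scalars are complex; a real affine action can be complexified. We write $p'$ for the exponent conjugate to $p$ and $\langle\cdot,\cdot\rangle$ for the bilinear pairing of $L^p$ with $L^{p'}$. For a function $\varphi$ and a finitely supported measure $\nu$, we put $\varphi(\nu)=\sum_g\nu(g)\varphi(g)$.

\subsection{Multipliers and Property A}\label{ss:mult}
Let $G$ be a countable group. A function $\varphi:G\to\mathbb C$ is a \emph{Herz--Schur multiplier} if there are bounded maps $\xi,\eta$ from $G$ to an $L^2$-space with
\[
\varphi(x^{-1}y)=\langle\xi(y),\eta(x)\rangle\qquad(x,y\in G).
\]
The infimum of $\sup\|\xi\|\cdot\sup\|\eta\|$ is a norm on the space $B_2(G)$ of multipliers. The completion $Q(G)$ of $\ell^1(G)$ in the dual norm satisfies $Q(G)^*=B_2(G)$, which defines the weak$^*$ topology.

The group has the \emph{AP} if the constant function $1$ is in the weak$^*$ closure of the finitely supported functions. It is \emph{weakly amenable} if $1$ is the pointwise limit of a bounded sequence of finitely supported multipliers. It has the \emph{weak Haagerup property} if the same holds for multipliers in $c_0(G)$.

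There is a unique left invariant mean $m$ on $B_2(G)$ \cite{HKdL}. The group has \emph{Property \Ts{}} if $m\in Q(G)$. This property passes to quotients. If $G$ is infinite, $m$ vanishes on $B_2(G)\cap c_0(G)$ while $m(1)=1$. Hence an infinite group with Property \Ts{} has none of the three properties above.

A finitely generated group has \emph{Property A} if for every $\varepsilon>0$ there are $R<\infty$ and probability measures $\mu_x$, supported in the balls $B(x,R)$, with $\|\mu_x-\mu_{x'}\|_1\le\varepsilon$ for all adjacent $x,x'$. This is equivalent to exactness (see \cite[Chapter 5]{BO}).

\subsection{Graphical small cancellation}\label{ss:sc}
Let $\Theta=\bigsqcup_i\Theta_i$ be a disjoint union of finite connected graphs, each containing a cycle, whose edges are oriented and labeled by $a$ or $b$. We assume that the labeling is \emph{reduced}: no two edges with the same label have the same origin or the same terminus. A path is then determined by its label and any one of its vertices, together with the position of that vertex on the path.

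The group $G(\Theta)$ has generators $a,b$, and its relations are the labels of closed paths in $\Theta$. A \emph{piece} is a non-backtracking path in $\Theta$ whose label is also read on a different path in $\Theta$. We say that $\Theta$ is $C'(\lambda)$ if every piece in $\Theta_i$ is shorter than $\lambda\girth(\Theta_i)$, for each $i$.

A \emph{relator} is a label-preserving map from some $\Theta_i$ to the Cayley graph $X$ of $G(\Theta)$. We use the same word for its image. A non-backtracking path contained in two distinct relators is a piece in both. We need the following standard facts.

\begin{proposition}[\cite{Oll,Gru,GS}]\label{prop:sc}
Suppose that $\Theta$ is $C'(1/6)$.
\begin{enumerate}
\item Every relator is an isometric embedding, and it contains each geodesic of $X$ joining two of its vertices.
\item $G(\Theta)$ is torsion-free. It is hyperbolic if $\Theta$ has finitely many components.
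\item Every closed path in $X$ bounds a van Kampen diagram in which the label of each face is read on a simple closed path of $\Theta$ and each interior arc is a piece.
\end{enumerate}
\end{proposition}

\section{Random Samples of Edges}\label{sec:sample}

Fix the constants $D=2000$ and $L=2D+2$. For $k\ge1$, put
\[
N_k=2^{(L-1)k},\qquad d_k=4^k,
\]
and let $W_k$ be a set of size $2^{Lk}$. The sets $W_k$ are pairwise disjoint. They will become sets of words in \S\ref{sec:group}.

\begin{lemma}\label{lem:base}
There are simple graphs $\Delta_k^0\subseteq\Delta_k$ on a common set $V_k$ of $N_k$ vertices such that
\begin{enumerate}
\item $\Delta^0_k$ has maximal degree at most $d_k$ and at least $N_kd_k/4$ edges;
\item $\Delta_k$ has girth at least $D$ and diameter less than $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_k^0$ be maximal among graphs on $V_k$ with degrees at most $d_k$ and no cycle shorter than $D$. By maximality, any two vertices of degree less than $d_k$ are at distance less than $D-1$. There are therefore at most $d_k^D\le N_k/2$ such vertices, which gives (1). Now add edges, ignoring degrees, for as long as no cycle shorter than $D$ appears. The resulting graph satisfies (2).
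\end{proof}

Orient the edges of $\Delta_k$ arbitrarily.

\begin{definition}[Samples]
Let $k\ge1$ and $s\in\{1,a,b\}$. For each $v\in W_k\cup W_{k+1}$, choose an edge $e_{k,s}(v)=(x_v\to y_v)$ of $\Delta^0_k$ uniformly at random. All choices, for all $k$, $s$ and $v$, are independent. We say that $v$ is \emph{lost} at $(k,s)$ if $e_{k,s}(v)=e_{k,s}(v')$ for some $v'\ne v$.

The \emph{sampling operator} $A_{k,s}$ acts on functions $u$ on $V_k$ by
\[
(A_{k,s}u)(x)=\frac{N_k}{|W_k|}\sum_{v\in W_k,\ x_v=x}u(y_v).
\]
The operator $A'_{k,s}$ is given by the same formula with $W_{k+1}$ in place of $W_k$.

A triple $(v_1,v_2,v_3)$ of distinct elements of $W_k\cup W_{k+1}$ is a \emph{chain} at $(k,s)$ if $e_{k,s}(v_2)$ shares a vertex with each of $e_{k,s}(v_1)$ and $e_{k,s}(v_3)$.
\end{definition}

We use the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}. Let $Z_j$ be independent centered real $N\times N$ matrices with $\|Z_j\|\le R$, and let $\sigma^2$ bound the norms of both $\sum\mathbb E Z_jZ_j^T$ and $\sum\mathbb E Z_j^TZ_j$. Then
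\begin{equation}\label{eq:bern}
\mathbb P\Big(\Big\|\sum_jZ_j\Big\|\ge t\Big)\le2N\exp\Big(-\frac{t^2/2}{\sigma^2+Rt/3}\Big).
\end{equation}
For $1<p<\infty$, put $\theta(p)=2\min\{1/p,1/p'\}\in(0,1]$.

\begin{proposition}\label{prop:sample}
If $k_0$ is large enough, then with positive probability the following hold for all $k\ge k_0$ and $s\in\{1,a,b\}$.
\begin{enumerate}
\item $\|A_{k,s}-A'_{k,s}\|_{p\to p}\le16\cdot2^{-\theta(p)k/4}$ for all $1<p<\infty$.
\item In each of $W_k$ and $W_{k+1}$, the proportion of elements lost at $(k,s)$ is at most $2^{-k/2}$.
\item No chain at $(k,s)$ is also a chain at a pair $(k',s')\ne(k,s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to show that the probability of failure at $(k,s)$ is summable in $k$. Write $N=N_k$ and $q=2^k$.

(1) Let $A$ be either sampling operator and let $M$ be the size of its sample, so that $N/M\le1/q$. Then $A$ is a sum of $M$ independent copies of $Y=\frac NM E_{xy}$, where $x\to y$ is a uniform edge of $\Delta_k^0$ and $E_{xy}$ is a matrix unit. The two sampling operators have the same expectation $\bar A$.

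By Lemma~\ref{lem:base}, a given vertex lies on the random edge with probability at most $4/N$. Hence $\mathbb EYY^T$ and $\mathbb EY^TY$ have norm at most $4N/M^2$. Centering only decreases these two positive matrices. So \eqref{eq:bern} applies to $A-\bar A$ with $\sigma^2=4/q$ and $R=2/q$, and gives
\[
\mathbb P\big(\|A-\bar A\|_{2\to2}\ge q^{-1/4}\big)\le2N\exp(-\sqrt q/10).
\]
Each row sum and each column sum of $A$ is a sum of independent variables in $[0,1/q]$, with total mean at most $4$ and total variance at most $4/q$. By the scalar Bernstein inequality, it exceeds $8$ with probability at most $e^{-q}$.

Since $N$ is a fixed power of $q$, these probabilities are summable, even after a union bound over rows and columns. Outside the exceptional events, $A_{k,s}-A'_{k,s}$ has norm at most $2q^{-1/4}$ on $\ell^2$ and at most $16$ on $\ell^1$ and $\ell^\infty$. The Riesz--Thorin theorem gives (1).

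(2) A given element is lost with probability at most
\[
\frac{|W_k|+|W_{k+1}|}{Nd_k/4}\le2^{L+3-k}.
\]
By Markov's inequality, (2) fails with probability at most $2^{L+4-k/2}$.

(3) A given edge of $\Delta_k^0$ meets a random one with probability at most $8/N$. So a given triple is a chain at $(k,s)$ with probability at most $(8/N)^2$. Only the at most eight other pairs $(k',s')$ with $|k-k'|\le1$ involve the same elements, and for these $N_{k'}\ge2^{-L}N$. By independence, the expected number of triples violating (3) is at most a constant times
\[
2^{3Lk}N^{-4}=2^{-(L-4)k}.\qedhere
\]
\end{proof}

From now on we fix $k_0$ and an outcome as in Proposition~\ref{prop:sample}. We take $k_0$ large enough for \eqref{eq:length} below to hold as well.

\section{The Group}\label{sec:group}

\begin{definition}[Words and Cores]
For $j\ge1$, let $B_j$ be the block $ab^j$. A \emph{word of level $k$} is a word
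\[
B_{5k+2}\;w\;B_{5k+3}\;w\;B_{5k+4}\;w\;a,
\]
where $w$ is a product of $2Lk$ blocks, each equal to $B_{5k}$ or $B_{5k+1}$. Its \emph{core} is the subword $B_{5k+3}\,w\,a$, whose last letter is the first letter of $B_{5k+4}$.
\end{definition}

There are $2^{2Lk}$ words of level $k$. We identify $W_k$ with $2^{Lk}$ of them and call the others \emph{spare}. There are at least $3N_k^2$ spare words of level $k$. Put $\ell_k=40Lk^2$. For $k\ge k_0$, every word $v$ of level $k$ or $k+1$ satisfies
\begin{equation}\label{eq:length}
|v|+1\le\ell_k,\qquad|\mathrm{core}(v)|\ge\ell_k/4.
\end{equation}

\begin{definition}[The Presentation]\label{def:pres}
For $k\ge k_0$ and $s\in\{1,a,b\}$, label a copy of $\Delta_k$ as follows.
\begin{itemize}
\item If $v\in W_k$ is not lost at $(k,s)$, the edge $e_{k,s}(v)$ has label $v$.
\item If $v\in W_{k+1}$ is not lost at $(k,s)$, the edge $e_{k,s}(v)$ has label $sv$, where $1$ is the empty word.
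\item Every other edge is labeled by a spare word $v$ of level $k$. No spare word is used twice in the whole construction.
\end{itemize}
In each case we say that the edge \emph{carries} $v$. Replace every edge by a directed path spelling its label. At each vertex $u\in V_k$, identify the common prefixes of the outgoing paths and the common suffixes of the incoming paths. Call the result $\Theta_{k,s}$. We set
\[
\Theta=\bigsqcup_{k\ge k_0,\ s}\Theta_{k,s},\qquad G=G(\Theta).
\]
\end{definition}

Let us describe $\Theta_{k,s}$. Its labels form two families, according to the level of the word carried. Two labels in the same family have different strings $w$. So their common prefix ends by the end of the first copy of $w$, and their common suffix lies in the final $wa$. For labels in different families, the common prefix is a prefix of $ab^{5k+2}$ and the common suffix is a suffix of $b^{5k+1}a$.

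Thus no edge of a core is identified with another edge, and the labeling is reduced. The graph $\Theta_{k,s}$ consists of a tree $T_u$ of radius at most $\ell_k$ around each $u\in V_k$, together with one arc for each edge of $\Delta_k$, spelling the core. We call these arcs cores too. The cores traversed by a non-backtracking path follow a non-backtracking path in $\Delta_k$.

\begin{lemma}\label{lem:sc}
The graph $\Theta$ is $C'(1/40)$.
\end{lemma}

\begin{proof}
A simple closed path in $\Theta_{k,s}$ traverses at least $D$ cores. By \eqref{eq:length},
\[
\girth(\Theta_{k,s})\ge D\ell_k/4=500\,\ell_k.
\]

We first observe that cores can be recognized from their labels. Every directed path in $\Theta$ lies in a concatenation of the paths associated with edges. In a concatenation of labels, each maximal run of $b$'s either has length one or belongs to a block, because every label ends with $a$. So $ab^{5j+3}a$ occurs only at the start of the core of a word of level $j$, and the blocks that follow determine that word. Hence any path that spells the core of $v$ is the core of an edge carrying $v$.

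Let $P$ be a piece in $\Theta_{k,s}$, and let $P'\ne P$ have the same label. Suppose that $P$ traverses three consecutive cores, on edges carrying $v_1,v_2,v_3$. By the observation, $P$ and $P'$ traverse cores at the same positions. So $P'$ also traverses three consecutive cores, on edges carrying $v_1,v_2,v_3$.

Each word is carried at most once in each component. If $P'$ were in $\Theta_{k,s}$, it would share a core with $P$ at the same position, and would equal $P$. So $P'$ lies in another component. The $v_i$ are then not spare, and they form a chain at two different pairs. This contradicts Proposition~\ref{prop:sample}(3).

Therefore $P$ contains at most two complete cores. It consists of at most four complete or partial cores and at most three passages through trees $T_u$. Hence
\[
|P|\le10\,\ell_k<\girth(\Theta_{k,s})/40.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:growth}
There is $C<\infty$ such that for all $r\ge1$, every ball of radius $r$ in a component of $\Theta$ has at most $e^{C\sqrt r}$ vertices.
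\end{lemma}

\begin{proof}
The component $\Theta_{k,s}$ has at most $N_k^2\ell_k\le e^{C'k}$ vertices, with $C'$ independent of $k$. This is enough when $k\le\sqrt r$.

Suppose that $k>\sqrt r$. Near $u\in V_k$, the graph is the union of four rooted trees: a prefix tree and a suffix tree for each family. Within one of these trees, branching occurs only where a block could be completed in two ways. Its branch vertices are therefore more than $5k$ apart. The only other possible branch vertices are $u$, the vertex where the two prefix trees separate, and the vertex where the two suffix trees separate.

A non-backtracking path of length $k$ meets at most one tree $T_u$. It therefore contains at most seven vertices of degree greater than $2$. All degrees are at most $4$, so a ball of radius $r$ has at most $4(r+1)3^{7(r/k+1)}$ vertices. Since $r/k<\sqrt r$, the lemma follows.
\end{proof}

The next theorem converts this bound into Property A. Its proof is independent of the construction and is given in the Appendix.

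\begin{theorem}\label{thm:A}
Let $\Theta$ be a $C'(1/40)$ graph with finite components. Let $h(r)$ be the largest number of vertices in a ball of radius $r$ in a component. If $\frac1r\log h(r)\to0$, then $G(\Theta)$ has Property A.
\end{theorem}

\section{Invariant Means and Actions on $L^p$}\label{sec:mean}

Multipliers and cocycles can be treated together by means of a local norm.

\begin{definition}[Local Multiplier Norm]
For $\varphi:G\to\mathbb C$, $1<p<\infty$ and $r\ge1$, let $\|\varphi\|_{p,r}$ be the infimum of the numbers $c$ with the following property. There are a measure space $\Omega$ and maps $\xi:B(1,r)\to L^p(\Omega)$ and $\eta:B(1,r)\to L^{p'}(\Omega)$ such that $\|\xi(y)\|\le c$, $\|\eta(x)\|\le1$ and
\[
\varphi(x^{-1}y)=\langle\xi(y),\eta(x)\rangle\qquad(x,y\in B(1,r)).
\]
\end{definition}

Let $\nu_k$ be the image in $G$ of the uniform probability measure on $W_k$, and put $r_k=D\ell_k$. The following estimate is the source of all the rigidity of $G$.

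\begin{proposition}\label{prop:key}
For all $k\ge k_0$, $s\in\{1,a,b\}$, $1<p<\infty$ and $\varphi:G\to\mathbb C$,
\[
|\varphi(\nu_k)-\varphi(s\nu_{k+1})|\le20\cdot2^{-\theta(p)k/4}\,\|\varphi\|_{p,r_k}.
\]
\end{proposition}

\begin{proof}
Let $c,\xi,\eta$ be as in the definition, with $r=r_k$. Choose a relator $\Theta_{k,s}\to X$ that sends some vertex of $V_k$ to the identity, and let $f:V_k\to G$ be its restriction. For each edge $x\to y$ of $\Delta_k$, the element $f(x)^{-1}f(y)$ is the label of that edge. Since $\Delta_k$ has diameter less than $D$, the image of $f$ lies in $B(1,r_k)$.

Define
\begin{align*}
S&=\frac1{|W_k|}\sum_{v\in W_k}\varphi\big(f(x_v)^{-1}f(y_v)\big),\\
S'&=\frac1{|W_{k+1}|}\sum_{v\in W_{k+1}}\varphi\big(f(x_v)^{-1}f(y_v)\big).
\end{align*}
If $v$ is not lost, its term equals $\varphi(v)$ in $S$ and $\varphi(sv)$ in $S'$. All the values of $\varphi$ involved, including those for lost words, have modulus at most $c$. So Proposition~\ref{prop:sample}(2) gives
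\begin{equation}\label{eq:lost}
|S-\varphi(\nu_k)|+|S'-\varphi(s\nu_{k+1})|\le4\cdot2^{-k/2}c.
\end{equation}

Put $T=A_{k,s}-A'_{k,s}$. By the definition of the sampling operators,
\[
S-S'=\frac1{N_k}\sum_{x\in V_k}\big\langle(T(\xi\circ f))(x),\eta(f(x))\big\rangle.
\]
By Fubini's theorem, the norm of $T$ on $L^p(V_k;L^p(\Omega))$ is at most its scalar norm $\|T\|_{p\to p}$. H\"older's inequality and Proposition~\ref{prop:sample}(1) now give
\[
|S-S'|\le\|T\|_{p\to p}\,c\le16\cdot2^{-\theta(p)k/4}c.
\]
Adding this to \eqref{eq:lost} completes the proof.
\end{proof}

We can now prove Theorem~\ref{thm:main}, in the following form.

\begin{theorem}\label{thm:main2}
The group $G$ of Definition~\ref{def:pres} is an infinite torsion-free graphical $C'(1/40)$ group with Property A and Property \Ts. For $1<p<\infty$, each of its uniformly Lipschitz affine actions on an $L^p$-space has a fixed point.
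\end{theorem}

\begin{proof}
By Lemma~\ref{lem:sc} and Proposition~\ref{prop:sc}, $G$ is torsion-free and its Cayley graph contains every $\Theta_{k,s}$. In particular $G$ is infinite. Property A follows from Lemma~\ref{lem:growth} and Theorem~\ref{thm:A}.

\medskip\noindent\textbf{Property \Ts.}
We have $\|\varphi\|_{2,r}\le\|\varphi\|_{B_2(G)}$ for all $r$. So Proposition~\ref{prop:key} gives
\[
\|\nu_k-s\nu_{k+1}\|_{Q(G)}\le20\cdot2^{-k/4}\qquad(s\in\{1,a,b\}).
\]
Taking $s=1$, we see that $\nu_k$ converges in $Q(G)$ to some $m$. As a limit of probability measures, $m$ is a mean on $B_2(G)$. Taking $s=a$ and $s=b$, we get $m(\varphi(s\,\cdot))=m(\varphi)$ for all $\varphi\in B_2(G)$. Thus $m$ is the left invariant mean, and it belongs to $Q(G)$.

\medskip\noindent\textbf{Fixed points.}
Let $g\cdot z=\pi(g)z+\beta(g)$ be a uniformly Lipschitz affine action on $L^p(\Omega)$. Choose $K\ge1$ with $\|\pi(g)\|\le K$ and $\|\beta(g)\|\le K|g|$ for all $g$. Let $\zeta\in L^{p'}(\Omega)$ be a unit vector, and put $\varphi(g)=\langle\beta(g),\zeta\rangle$. The cocycle identity gives
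\[
\varphi(x^{-1}y)=\langle\beta(y),\pi(x^{-1})^*\zeta\rangle+\varphi(x^{-1}).
\]
Add one atom to $\Omega$. For $x,y\in B(1,r)$, the right side is then the pairing of
\[
\big(\beta(y),\,Kr\big)\quad\text{with}\quad\big(\pi(x^{-1})^*\zeta,\ \varphi(x^{-1})/(Kr)\big).
\]
Hence $\|\varphi\|_{p,r}\le2K(K+1)r$.

Let $z_k=\sum_g\nu_k(g)\beta(g)$. Then $\varphi(\nu_k)=\langle z_k,\zeta\rangle$ and $\varphi(s\nu_{k+1})=\langle s\cdot z_{k+1},\zeta\rangle$. Taking the supremum over $\zeta$ in Proposition~\ref{prop:key}, we obtain
\[
\|z_k-s\cdot z_{k+1}\|\le40K(K+1)\,r_k\,2^{-\theta(p)k/4}.
\]
The right side is summable, because $r_k$ is a constant multiple of $k^2$. So $z_k$ converges, and its limit is fixed by $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) The first assertion was explained in \S\ref{ss:mult}. For the second, a discrete group has the AP if and only if its reduced $C^*$-algebra has the operator space approximation property \cite{HK}.

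(2) Let $G_n$ be the group presented by the graphs $\Theta_{k,s}$ with $k\le n$. It is torsion-free and hyperbolic by Proposition~\ref{prop:sc}, and $G$ is the direct limit of the $G_n$. Any homomorphism from a finitely presented group to $G$ factors through some $G_n$. In particular, every finitely presented subgroup of $G$ embeds in a hyperbolic group. It is therefore weakly amenable \cite{Oz08} and is not $\mathbb Z^2$.

(3) Such a homomorphism factors through some $G_n$. Its image in $G_n$ is weakly amenable and has Property \Ts. So this image is finite, and hence trivial. The groups $G_n$ are infinite and weakly amenable, so they do not have Property \Ts, and they converge to $G$ as marked groups.

(4) Every finitely generated group with Property A has a proper uniformly Lipschitz affine action on $\ell^1$ \cite[Theorem B]{GVZ}. For $p>1$, apply Theorem~\ref{thm:main2}.
\end{proof}

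\appendix
\section{Proof of Theorem~\ref{thm:A}}

Throughout, $\Theta$ is a $C'(1/40)$ graph with finite components, and $X$ is the Cayley graph of $G(\Theta)$. We may assume that $X$ is infinite.

A relator $Y$ is \emph{long on} a geodesic $\gamma$ if it contains a subpath of $\gamma$ of length at least $\girth(Y)/8$. Such a subpath is not a piece, so it lies in no other relator. By Proposition~\ref{prop:sc}(1), the intersection of a relator with a geodesic is always empty or a subpath.

\subsection{Triangles with a short side}

\begin{lemma}\label{lem:tri}
Let $\alpha,\beta,\gamma$ be the sides of a geodesic triangle in $X$, with $|\beta|\le r$. Let $z$ be a vertex of $\alpha$ with $d(z,\beta)>4r$. Then $z$ lies on $\gamma$ or in a relator that is long on $\gamma$.
\end{lemma}

\begin{proof}
Assume that $z\notin\gamma$. Let $\alpha'$ be the maximal subpath of $\alpha$ through $z$ with no interior vertex on $\beta\cup\gamma$. Its endpoints lie on $\beta\cup\gamma$. They can be joined by a simple path made of at most one subpath of $\beta$ and at most one subpath of $\gamma$. Together with $\alpha'$, this gives a simple closed path with at most three geodesic sides. Fill it with a diagram as in Proposition~\ref{prop:sc}(3). The diagram is a disc, because its boundary is simple.

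Let $\Phi$ be a face. Each of its interior arcs is shorter than $|\partial\Phi|/40$. Any two vertices of $\partial\Phi$ are at distance at most $|\partial\Phi|/2$ in $X$. So each geodesic side contains at most half of the edges of $\partial\Phi$.

We claim that every face has at most nine interior arcs. This is clear if there is only one face. Otherwise, suppress the vertices of degree $2$. Let $e(\Phi)$ and $i(\Phi)$ be the numbers of exterior and interior arcs of $\Phi$, and put $\kappa(\Phi)=6-2e(\Phi)-i(\Phi)$. Euler's formula gives
\[
\sum_\Phi\kappa(\Phi)=6+2\sum_v(\deg v-3)\ge6.
\]
We have $\kappa(\Phi)\le0$ in each of the following cases:
\begin{itemize}
\item $e(\Phi)=0$, since then $i(\Phi)>40$;
\item $e(\Phi)=1$ and the exterior arc lies in one side, since then $i(\Phi)>20$;
\item $e(\Phi)\ge2$, since then $i(\Phi)\ge e(\Phi)$.
\end{itemize}
Every remaining face has a corner in the interior of its unique exterior arc. There are at most three such faces, and each has $\kappa\le3$. It follows that $\kappa(\Phi)\ge-3$ for every face, which proves the claim.

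Now let $\Phi$ be a face containing $z$. Its interior arcs make up less than a quarter of $\partial\Phi$, and $\alpha'$ makes up at most half. If $\partial\Phi$ meets $\beta$, then $|\partial\Phi|\ge2d(z,\beta)>8r$. So in all cases $\beta$ makes up less than an eighth of $\partial\Phi$. Hence more than an eighth of $\partial\Phi$ lies on $\gamma$. The relator containing $\partial\Phi$ contains $z$ and is long on $\gamma$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\gamma$ be a geodesic starting at $x$, and let $r\ge1$ be an integer. At most $5r+2$ relators are long on $\gamma$ and meet $B(x,r)$.
\end{lemma}

\begin{proof}
Let $Y$ be such a relator. Let $z\in Y\cap B(x,r)$, and let $w$ be the first vertex of $\gamma$ in $Y$. We show that $d(x,w)\le5r+1$.

If not, let $u$ be the vertex of $\gamma$ just before $w$. Consider a geodesic triangle with vertices $x,z,w$ whose side from $x$ to $w$ lies on $\gamma$. The side $[z,w]$ lies in $Y$, and $d(u,[x,z])>4r$. By Lemma~\ref{lem:tri}, $u$ lies on $[z,w]$ or in a relator that is long on $[z,w]$. Such a relator must be $Y$. In both cases $u\in Y$, contrary to the choice of $w$.

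Finally, suppose that two relators long on $\gamma$ have the same first vertex $w$. Then one of their intersections with $\gamma$ contains the other, so the relators coincide. Thus $w$ determines $Y$, and there are at most $5r+2$ choices for $w$.
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $n\ge2$ and a vertex $o$. Let $x$ be a vertex with $d(x,o)\ge10n$. For $0\le j\le n$, let $F_j(x)$ be the set of vertices $z$ that lie on a geodesic from some $y\in B(x,j)$ to $o$ and satisfy $d(y,z)=7n$. These sets are nonempty, increase with $j$, and lie in $B(x,8n)$.

Fix a geodesic $\gamma$ from $x$ to $o$. Let $z\in F_n(x)$, with $y$ as above. Then $d(z,[x,y])\ge6n$. By Lemma~\ref{lem:tri}, $z$ lies on $\gamma$ or in a relator that is long on $\gamma$. By Lemma~\ref{lem:count}, at most $40n+2$ such relators meet $B(x,8n)$. Relators are isometrically embedded, so each contains at most $h(16n)$ vertices of this ball. Therefore
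\[
|F_n(x)|\le H(n):=8n+1+(40n+2)\,h(16n),
\]
and $\frac1n\log H(n)\to0$ by hypothesis.

Let $u_F$ denote the uniform probability measure on a finite set $F$, and define
\[
\mu^o_x=\frac1{n-1}\sum_{j=1}^{n-1}u_{F_j(x)}.
\]
Let $x'$ be adjacent to $x$, with $d(x',o)\ge10n$. Both $F_j(x)$ and $F_j(x')$ contain $F_{j-1}(x)$ and are contained in $F_{j+1}(x)$. Hence
\[
\|u_{F_j(x)}-u_{F_j(x')}\|_1\le2\Big(1-\frac{|F_{j-1}(x)|}{|F_{j+1}(x)|}\Big)\le2\log\frac{|F_{j+1}(x)|}{|F_{j-1}(x)|}.
\]
The sum over $j$ telescopes, and we get
\[
\|\mu^o_x-\mu^o_{x'}\|_1\le\frac{4\log H(n)}{n-1}.
\]

Each $\mu^o_x$ is supported in the finite set $B(x,8n)$. By a diagonal argument, there is a sequence $o\to\infty$ along which $\mu^o_x$ converges for every $x$. The limits $\mu_x$ are probability measures on $B(x,8n)$, and they satisfy the last inequality for all adjacent $x,x'$. Since its right side tends to $0$ as $n\to\infty$, the group has Property A.
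\end{proof}

\begin{thebibliography}{HKdL}
\bibitem[AO]{AO} G. Arzhantseva and D. Osajda, \emph{Infinitely presented small cancellation groups have the Haagerup property}, J. Topol. Anal. 7 (2015).
\bibitem[BO]{BO} N. Brown and N. Ozawa, \emph{$C^*$-Algebras and Finite-Dimensional Approximations}, Grad. Stud. Math. 88, AMS, 2008.
\bibitem[GVZ]{GVZ} C. Gartland, I. Vergara and T. Zheng, \emph{$L_1$ actions and embeddings of Property A spaces}, arXiv:2606.17346.
\bibitem[GZ]{GZ} C. Gartland and T. Zheng, \emph{Uniformly Lipschitz hyperbolic group actions on $\ell^p$}, arXiv:2609.30583.
\bibitem[Gro]{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
\bibitem[Gru]{Gru} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[GS]{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018).
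\bibitem[HKdL]{HKdL} U. Haagerup, S. Knudby and T. de Laat, \emph{A complete characterization of connected Lie groups with the Approximation Property}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[HK]{HK} U. Haagerup and J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994).
\bibitem[LdlS]{LdlS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).
\bibitem[LSW]{LSW} J. L\'ecureux, M. de la Salle and S. Witzel, \emph{Strong Property (T), weak amenability and $\ell^p$-cohomology in $\tilde A_2$-buildings}, arXiv:2010.07043.
\bibitem[NS]{NS} A. Naor and L. Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. 147 (2011).
\bibitem[Nay]{Nay} S. Nayatani, \emph{Fixed-point property for affine actions on a Hilbert space}, arXiv:1705.02644.
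\bibitem[Oll]{Oll} Y. Ollivier, \emph{On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).
\bibitem[Osa]{Osa} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020).
\bibitem[Oz]{Oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).
\bibitem[Sle]{Sle} L. Sledd, \emph{Assouad--Nagata dimension of finitely generated $C'(1/6)$ groups}, arXiv preprint, 2020.
\bibitem[Str]{Str} R. Strebel, \emph{Small cancellation groups}, appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser, 1990.
\bibitem[Tro]{Tro} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).
\bibitem[Ver]{Ver} I. Vergara, \emph{Property (T) for uniformly bounded representations and weak$^*$-continuity of invariant means}, arXiv:2212.13275.
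\bibitem[Yu]{Yu} G. Yu, \emph{Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces}, Geom. Funct. Anal. 15 (2005).
\end{thebibliography}

\end{document}
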